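\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}

\title{Symplectic singularities, integral gradings, and maximal symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brylinski and Kostant showed that the Poisson algebra of a cover of a nilpotent orbit has a canonical grading by integers, whose degree 2 part is the maximal semisimple symmetry algebra. We extend this, with ``reductive'' in place of ``semisimple'', to every symplectic singularity. We start from the hyperk\"ahler cone of Xu--Zhuang and Odaka, whose weights are a priori real. We prove that the weights are integers and that $\SU$ acts, which settles a conjecture of Namikawa and Odaka. The functions of degree $k$ form an orthogonal or a symplectic module according to the parity of $k$, and this property characterizes the grading. As an application, the hyperk\"ahler metric is algebraic.
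\end{abstract}

\maketitle

Nilpotent orbits are the model for much of the theory of symplectic singularities. Let $M$ be a cover of a nilpotent orbit in a complex semisimple Lie algebra $\g$, and let $R$ be its ring of regular functions. Brylinski and Kostant [4] showed that $R$ has a canonical grading by nonnegative integers, with Poisson bracket of degree $-2$, and that $R[2]$ is the largest semisimple Lie subalgebra containing $\g$. They also listed the simple pairs $\g\subset R[2]$; an omission in the list was found by Panyushev [16]. Their theory rests on the Jacobson--Morozov theorem. The degrees are integers because they are highest weights of $\mathfrak{sl}(2)$.

A general symplectic singularity, in the sense of Beauville [1], comes with no group. Even the existence of a grading was a conjecture of Kaledin [9]. Namikawa and Odaka [14] proved it under a smoothability hypothesis, and Xu and Zhuang [19] proved it in general. Odaka [15] then showed that the resulting cone always has a hyperk\"ahler metric. This gives a canonical grading, but by \emph{real} numbers. Namikawa and Odaka conjectured that it comes from an action of $\C^*$, which extends on the regular locus to an action of the nonzero quaternions (see [14, Conjecture 4.11] and [15, \S1]). They proved this under further hypotheses, and for isolated singularities see also [11]. The general case is left open in [15].

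In this paper we prove that conjecture and use it to remove the group from the main theorem of [4]. A hyperk\"ahler cone carries three Killing fields spanning $\mathfrak{su}(2)$; see Swann [17], and Kronheimer [10] for nilpotent orbits. It is well known that if they integrate to a group action, then homogeneous functions are highest weight vectors and acquire a conjugation (cf.\ [7]). The difficulty is that the metric is incomplete, so the flows might run into the singular locus. We reverse the order of the argument. We first show that each homogeneous function generates a unitary $\mathfrak{su}(2)$-module, and we then build the flows from these modules.

\section{The canonical grading and the maximal symmetry algebra}

Let $(Y,y)$ be a symplectic singularity of dimension $n>0$. Let $\Oh$ be its completed local ring, a Poisson algebra with maximal ideal $\mathfrak m$. A \emph{graded model} of $\Oh$ is a finitely generated graded Poisson subalgebra
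\[
R=\bigoplus_{k\in\mathbb Z,\ k\ge0}R[k],\qquad R[0]=\C,\qquad \{R[k],R[l]\}\subset R[k+l-2],
\]
such that $\Oh=\prod_kR[k]$. Given a model, $N=\exp\ad\prod_{k\ge3}R[k]$ is a group of Poisson automorphisms of $\Oh$. The main result is the following.

\begin{theorem}
Every symplectic singularity has a graded model $R$ with these properties.
\begin{enumerate}
\item[(i)] $R[2]$ is a reductive Lie algebra and $R[1]+R[0]$ is a Heisenberg algebra. Each $R[k]$ is a completely reducible $R[2]$-module. It has an invariant nondegenerate bilinear form, symmetric for $k$ even and alternating for $k$ odd.
\item[(ii)] Let $R'$ be any graded model in which every $R'[k]$ is a self-dual $R'[2]$-module. Then an element of $N$ carries $R'[k]$ onto $R[k]$ for all $k$.
\item[(iii)] Every finite-dimensional semisimple Lie subalgebra $\g\subset\Oh$ with $\{\g,\mathfrak m\}\subset\mathfrak m$ is $N$-conjugate to a subalgebra of $R[2]$. The condition on $\g$ is automatic if $R[1]=0$.
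\item[(iv)] Suppose $Y$ is an affine cone with vertex $y$ and its symplectic form has weight $l>0$. Let $\g$ be a semisimple Lie algebra, possibly zero, of functions of weight $l$. Then one may take $R=\C[Y]$, with $\g\subset R[2]$, and with the new grading commuting with the given one.
\end{enumerate}
\end{theorem}

Theorem 1 will be deduced from statements about metrics. By a \emph{hyperk\"ahler cone} we mean a normal affine variety $X=\Spec R$ of dimension $n>0$ with the following data.
\begin{enumerate}
\item[(a)] A grading of $R$ by real numbers $\lambda\ge0$, with $R[0]=\C$. We write $o$ for the vertex and $E$ for the holomorphic Euler field, and put $Z=E+\bar E$ and $U=X_{\rm reg}\setminus\{o\}$.
\item[(b)] An algebraic symplectic form $\sigma$ on $X_{\rm reg}$ of weight 2.
\item[(c)] A K\"ahler metric on $U$ with $\nabla Z=\mathrm{id}$ and $\nabla\sigma=0$. The radius $r=|Z|$ lies between two positive multiples of a continuous proper function $X\to[0,\infty)$ that vanishes only at $o$.
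\end{enumerate}
We use the following result from two recent preprints. It is needed only to pass from cones to arbitrary singularities. Theorems 2, 3 and 4 do not depend on it.

\begin{thmA}[Xu--Zhuang, Odaka]
Every symplectic singularity is formally isomorphic, together with its symplectic form, to the vertex of a hyperk\"ahler cone.
\end{thmA}

The formal isomorphism is [19, Theorem 6.2]. The weight of $\sigma$ and the metric are in [15, Theorem 1.2, Corollary 1.3 and Lemma 2.1], and $\nabla\sigma=0$ is [15, Theorem 1.1]. The reductivity of $R[2]$, and conjugacy statements such as (iii) for the real grading, can also be obtained from these papers. What is new in Theorem 1 is the integrality, the bilinear forms, and the characterization (ii).

Put $\varphi=r^2$. Let $h=(\varphi_{a\bar b})$ be the Hermitian form of the metric, which we use to measure complex vectors and forms. At each point there is a unitary coframe in which $\sigma=\sum c_i\,dp_i\wedge dq_i$ with $c_i>0$. Since $\sigma$ is parallel, the $c_i$ are constant and their eigenspaces are parallel. Rescaling the metric on these eigenspaces does not change $\nabla$ and preserves (c). \emph{We always normalize the metric so that all $c_i=1$.}

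Let $I$ be the given complex structure. The rule $\sigma(v,J\bar v')=h(v,v')$, for $v,v'$ of type $(1,0)$, defines a parallel orthogonal complex structure $J$ anticommuting with $I$. Put $K=IJ$. The fields $IZ,JZ,KZ$ have skew covariant derivative, so they are Killing fields. They annihilate $r$ and span a Lie algebra $\kk\simeq\mathfrak{su}(2)$.

\begin{theorem}
Let $X$ be a hyperk\"ahler cone.
\begin{enumerate}
\item[(i)] $R[\lambda]=0$ unless $\lambda$ is an integer.
\item[(ii)] The fields in $\kk$ are complete on $U$ and generate an isometric action of $\SU$.
\item[(iii)] For every $p\in U$ there is a $\C^*$-equivariant morphism $\pi_p\colon\C^2\to X$ with
\[
\pi_p(1,0)=p,\qquad \pi_p(\C^2\setminus0)\subset U,\qquad \pi_p^*\sigma=r(p)^2\,ds\wedge dt .
\]
\end{enumerate}
\end{theorem}

Parts (i) and (ii) prove the conjecture of Namikawa and Odaka. Part (iii) takes the place of the Jacobson--Morozov theorem. The next result provides a conjugation of the kind asked for in [18, Problem 29], following Etingof and Stryker [7].

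\begin{theorem}
The ring $R$ of a hyperk\"ahler cone has an antilinear graded Poisson automorphism $f\mapsto f^\dagger$ whose square is $(-1)^k$ on $R[k]$. The elements of $R[2]$ fixed by $\dagger$ act on each $R[k]$ by skew-Hermitian operators for a positive definite inner product. If $0\ne f\in R[1]$, then $\{f,f^\dagger\}\neq0$.
\end{theorem}

\section{Comparison with nilpotent orbits}

We first check that Theorem 1 of [4] is recovered. Let $M$ cover a nilpotent orbit that projects nontrivially to each simple factor of $\g$. Then $\Spec R(M)$ is a conical symplectic singularity (see [13]). Part (iv) gives a grading of $R=R(M)$ with $\g\subset R[2]$. There is only one such grading, since $R$ is algebraic over the subalgebra generated by $\g$.

Here $R^\g=\C$, so the reductive algebra $R[2]$ has no center and is semisimple. Let $x_a$ be an orthonormal basis of $\g$. Suppose $\g$ is simple and $R[2]$ is a direct sum of two nonzero ideals. Both projections $\g^{(1)},\g^{(2)}$ of $\g$ are nonzero, and the invariant $\sum x_a^{(1)}x_a^{(2)}$ vanishes. Applying $\g^{(1)}$ repeatedly gives $\g^{(1)}\cdot\g^{(2)}=0$, which is impossible in a domain. So $R[2]$ is simple if $\g$ is.

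Next suppose a finite-dimensional Lie subalgebra of $R$ contains $\g$ and has top degree $k\ge3$. Its components of degree $k$ form a $\g$-module, which is abelian because $2k-2>k$. Let $f$ be a highest weight vector in it, of weight $\nu$. Since $\sum x_a^2=0$ in $R$,
\[
0=\{f,\{f,\textstyle\sum x_a^2\}\}=2\sum\{x_a,f\}^2=2(\nu,\nu)f^2 .
\]
Thus $f$ is invariant, a contradiction. So the subalgebra lies in $R[2]+R[1]+R[0]$.

Without a transitive group the changes in the statement are necessary. Let $\Gamma\subset\mathrm{Sp}(V)$ be finite. By (ii), the canonical grading of $V/\Gamma$ is the usual one, so $R[2]\simeq\mathfrak{sp}(V)^\Gamma$. This may be zero. For $R=\C[s^l,st,t^l]$ with $l\ge4$ it is the abelian algebra $\C st$. The powers of $st$ span abelian subalgebras of every dimension, so there is no largest finite-dimensional subalgebra containing $R[2]$. Giving the three generators the degrees $l+1,2,l-1$ produces a second graded model with the same $R[2]$. So self-duality cannot be replaced by reductivity in (ii).

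\section{Proof of integrality}

The proof rests on three estimates. The use of a logarithm together with cutoffs of small Laplacian follows Odaka's proof of his Bochner principle [15, \S2]. Here it is applied to functions that are not holomorphic. The difference quotients along holomorphic flows in Lemma 2 are an idea of Bedford and Taylor [2].

Embed $X$ in $\C^d$. The set $\Sigma=X\setminus U$ has codimension at least 2 in $X$. The real Hessian of $\varphi$ is twice the metric, so $\varphi$ is strictly plurisubharmonic (psh) on $U$ for every parallel orthogonal complex structure. It is locally bounded near $\Sigma$ and $X$ is normal. Hence it extends to a psh function on $X$, that is, one which is locally the restriction of a psh function on an open subset of $\C^d$ [6, \S1]. We may take these local extensions nonnegative. Note that $\varphi(o)=0$.

Put $\Delta=h^{a\bar b}\partial_a\partial_{\bar b}$, so that $\Delta\varphi=n$ and $|\partial\varphi|^2=\varphi$. Functions are integrated against the Riemannian volume. This is a constant multiple of $(dd^c\varphi)^n$, and also of $(\sigma\wedge\bar\sigma)^{n/2}$.

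An \emph{annulus} is a set $\Omega=\{p\in U: r_1\le r(p)\le r_2\}$ with $0<r_1<r_2$. It is relatively compact in $X\setminus\{o\}$. It has finite volume, since Monge--Amp\`ere measures of bounded psh functions are locally finite. \emph{Integrable} will mean integrable over every annulus. We write $\kappa$ for a nonzero smooth function of $r$, with values in $[0,1]$ and support in an annulus $\Omega$. Both $\partial\kappa$ and $\Delta\kappa$ are bounded.

\begin{lemma}
Given $\Omega$, there are $f_1,\dots,f_m\in R$ and smooth functions $\chi_L\colon U\to[0,1]$, $L=1,2,\dots$, with the following properties. The $\chi_L$ tend pointwise to $1$, each set $\Omega\cap\operatorname{supp}\chi_L$ is compact, and
\[
\int_\Omega\bigl(|\Delta\chi_L|+|\partial\chi_L|^2\bigr)\le CL^{-2},\qquad
|\Delta\chi_L|\le Ce^{2L}\sum|\partial f_i|^2 .
\]
\end{lemma}

\begin{proof}
Cover $\overline\Omega$ by finitely many balls $B'\subset\C^d$, each inside a larger concentric ball $B$ such that $\varphi$ has a bounded psh extension near $\overline B$. Choose polynomials $f_i$ with common zero set $\Sigma$. Scale them so that $\psi=\log\sum|f_i|^2$ is negative near each $\overline B$.

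Fix a smooth convex nondecreasing function $\gamma$ that equals $t$ for $t\ge-\frac12$, is constant for $t\le-3$, and has $\gamma',\gamma''>0$ on $[-2,-1]$. The functions $V_L=L\gamma(\psi/L)$ are smooth and psh on $\C^d$, and they decrease to $\psi$. The set $\Sigma$ has zero $(2n-3)$-dimensional Hausdorff measure. By [5, III.4.5 and III.4.9], the currents $V_L\,dd^cV_L\wedge[X]$ therefore converge weakly to a current $\psi\,dd^c\psi\wedge[X]$ of locally finite mass. They are negative near $\overline B$, so
\begin{equation}
\int_B(-V_L)\,dd^cV_L\wedge(dd^c|z|^2)^{n-1}\wedge[X]\le C
\end{equation}
uniformly in $L$.

We replace $|z|^2$ by $\varphi$ using the argument of Chern, Levine and Nirenberg. Say $B$ is the unit ball and $0\le\varphi\le M$ on it. Put $b_0=A(|z|^2-1)$ and $b=\max(\varphi-M-1,b_0)$. Take $A$ so large that $b=\varphi-M-1$ on $B'$. The function $b-b_0$ is nonnegative and has compact support in $B$. For any closed positive current $S$ of bidimension $(1,1)$ we get
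\[
\int_B(-V_L)\,dd^c(b-b_0)\wedge S=-\int_B(b-b_0)\,dd^cV_L\wedge S\le0 .
\]
Use this $n-1$ times to replace the factors $dd^cb$ by $dd^cb_0$, and then use (1). The result is $\int_\Omega(-V_L)\Delta V_L\le C$.

The integrand is nonnegative. On the shell $S_L=\{-2L\le\psi\le-L\}$ we have $-V_L\ge L/2$ and $\Delta V_L\ge c(\Delta\psi+|\partial\psi|^2/L)$ with $c>0$. Hence
\[
\int_{\Omega\cap S_L}\bigl(L\Delta\psi+|\partial\psi|^2\bigr)\le C .
\]
Take $\chi_L=\eta(\psi/L)$, where $\eta$ is smooth with values in $[0,1]$, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The first estimate follows. The second holds because $\Delta\psi$ and $|\partial\psi|^2$ both lie between $0$ and $e^{-\psi}\sum|\partial f_i|^2$.
\end{proof}

\begin{lemma}
For $f\in R$, every power of $|\partial f|$ is integrable.
\end{lemma}

\begin{proof}
Let $v\ge0$ be smooth and bounded on a neighborhood of $\Omega$ in $U$, with $\Delta v\ge0$. We claim that
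\begin{equation}
\int\kappa^2\,v\,|\partial f|^2\le C\int_\Omega v ,
\end{equation}
with $C$ independent of $v$. Put $M=\sup_\Omega|f|^2$, $\tau=\kappa\chi_L$ and $\zeta=\tau^2(M-|f|^2)$. Then $\zeta\ge0$ has compact support, so $\int v\Delta\zeta=\int\zeta\Delta v\ge0$. The product rule and the Cauchy--Schwarz inequality give
\[
\Delta\zeta\le-\tfrac12\tau^2|\partial f|^2+M\bigl(2|\Delta\tau|+10|\partial\tau|^2\bigr).
\]
Multiply by $v$, integrate, and let $L\to\infty$. Since $v$ is bounded, Lemma 1 removes the terms containing derivatives of $\chi_L$. This proves (2).

Let $\xi$ be the Hamiltonian field of $f$, so that $|\xi|=|\partial f|$. By normality $\xi$ is a derivation of $R$, so it extends to a polynomial field on $\C^d$ tangent to $X$. For all small complex $t$, its flow $\Phi_t$ therefore maps a fixed neighborhood of $\Omega$ in $U$ injectively into a fixed annulus $\Omega'$. The flow preserves $\sigma$, and hence the volume. Put
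\[
v_\delta=\delta^{-2}\Bigl(\frac1{2\pi}\int_0^{2\pi}\varphi\circ\Phi_{\delta e^{i\vartheta}}\,d\vartheta-\varphi\Bigr).
\]
For each small $\delta>0$ this function is smooth and bounded. The positive forms $dd^c(\varphi\circ\Phi_t)$ and $dd^c\varphi$ have the same determinant. The inequality of arithmetic and geometric means gives $\Delta(\varphi\circ\Phi_t)\ge n$, so $\Delta v_\delta\ge0$.

We also have $\partial_t\partial_{\bar t}(\varphi\circ\Phi_t)=|\partial f|^2\circ\Phi_t$. By Green's formula, $v_\delta$ is the average of $|\partial f|^2\circ\Phi_t$ for a probability measure on the disc $|t|\le\delta$. Thus $v_\delta\ge0$, and $v_\delta\to|\partial f|^2$ as $\delta\to0$. Jensen's inequality and the invariance of volume give $\int_\Omega v_\delta^j\le\int_{\Omega'}|\partial f|^{2j}$ for every integer $j\ge0$. Apply (2) to $v=v_\delta^j$ and use Fatou's lemma:
\[
\int\kappa^2|\partial f|^{2j+2}\le C\int_{\Omega'}|\partial f|^{2j}.
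\]
The lemma follows by induction on $j$.
\end{proof}

\begin{lemma}
Let $u$ be a complex harmonic function on $U$. If $|u|^2$ and $|\dbar u|^2$ are integrable, then so is $|\partial u|^2$.
\end{lemma}

\begin{proof}
Write $a=|\partial u|$ and $b=|\dbar u|$. For $T\ge1$ put
\[
\ell=T\log(1+|u|^2/T),\qquad \theta=T/(T+|u|^2).
\]
We have $\Delta|u|^2=a^2+b^2$ and $\bigl|\partial|u|^2\bigr|\le|u|(a+b)$. Therefore
\[
\Delta\ell\ \ge\ \theta(a^2+b^2)-\theta(1-\theta)(a+b)^2\ \ge\ \theta^2a^2-2\theta ab\ \ge\ \tfrac12\theta^2a^2-2b^2 .
\]
Multiply by $\kappa\chi_L$ and integrate by parts. Since $0\le\ell\le|u|^2$, we obtain
\begin{equation}
\tfrac12\int\kappa\chi_L\theta^2a^2\le\int_\Omega\bigl(2b^2+|u|^2|\Delta\kappa|\bigr)
+C\int_\Omega\ell\,|\partial\chi_L|+\int_\Omega\ell\,|\Delta\chi_L| .
\end{equation}

Fix $T$, and let constants depend on it. Then $\ell^2\le C|u|$, so $\ell\in L^2(\Omega)$. By Lemma 1 the middle term on the right tends to $0$ as $L\to\infty$.

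We split the last integral in two. Where $|u|\le e^{6L}$ we have $\ell\le CL$, so by Lemma 1 this part contributes $O(L^{-1})$. Where $|u|>e^{6L}$ we have $\ell\le Ce^{-3L}|u|$, so this part contributes at most
\[
Ce^{-L}\int_\Omega|u|\sum|\partial f_i|^2 .
\]
The integral is finite by Lemma 2. Hence the last term of (3) also tends to $0$. The first term on the right does not depend on $T$. Let $L\to\infty$ and then $T\to\infty$. Fatou's lemma gives $\int\kappa a^2<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem 2(i)]
Let $A,B$ be parallel endomorphisms of the complexified tangent bundle. Since $\nabla(AZ)=A$,
\begin{equation}
[AZ,BZ]=(BA-AB)Z,\qquad \mathcal L_{AZ}B=BA-AB .
\end{equation}
Let $Q$ be the projection onto vectors of type $(0,1)$. Put
\[
H=E-\bar E,\qquad F=J\bar E=JQZ .
\]
The field $F$ has type $(1,0)$ and length $r$. By (4), $(-\bar F,H,F)$ is a standard basis of $\kk\otimes\C\simeq\mathfrak{sl}(2)$, with $F$ the lowering operator. Under this identification $\kk$ is $\mathfrak{su}(2)$.

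Let $0\ne f\in R[\lambda]$, and put $u_j=F^jf/j!$ and $u_{-1}=0$. Since $\bar Ff=0$ and $Hf=\lambda f$,
\begin{equation}
Fu_j=(j+1)u_{j+1},\qquad -\bar Fu_{j+1}=(\lambda-j)u_j .
\end{equation}
Killing fields commute with $\Delta$, so every $u_j$ is harmonic. We claim that
\begin{equation}
du_j\circ Q=du_{j-1}\circ JQ,\qquad\text{and hence}\qquad |\dbar u_j|=|\partial u_{j-1}| .
\end{equation}
For $j=0$ this says that $f$ is holomorphic. By (4), $\mathcal L_FQ=-JQ$ and $\mathcal L_F(JQ)=0$. So applying $\mathcal L_F$ to the identity for $j$ gives the identity for $j+1$.

Now $u_0$ and $\partial u_0$ are square integrable. Suppose $\partial u_j$ is square integrable. Then so is $u_{j+1}$, by (5), and so is $\dbar u_{j+1}$, by (6). By Lemma 3, so is $\partial u_{j+1}$. Thus all $u_j$ and $du_j$ are square integrable.

Let $\xi\in\kk$, and let $v$ be a smooth real function with $|dv|$ integrable. We claim that $\int\kappa\,\xi v=0$. The field $\xi$ is divergence free, is bounded on $\Omega$, and annihilates $\kappa$. So the bounded function $v_T=T\arctan(v/T)$ satisfies
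\[
\int\kappa\chi_L\,\xi v_T=-\int\kappa\,v_T\,\xi\chi_L\longrightarrow0\qquad(L\to\infty).
\]
The claim follows by dominated convergence, first in $L$ and then in $T$.

Apply this to the real and imaginary parts of $u_i\bar u_j$. It shows that $\kk$ acts on the span of the $u_j$ by skew-Hermitian operators for the inner product
\[
\langle u,u'\rangle=\int\kappa\,u\,\overline{u'} .
\]
Then (5) gives $(j+1)\|u_{j+1}\|^2=(\lambda-j)\|u_j\|^2$, that is,
\[
\|u_j\|^2=\binom{\lambda}{j}\|f\|^2\qquad(j\ge0).
\]
If $\lambda$ were not an integer, one of these binomial coefficients would be negative. So $\lambda$ is an integer. Since $\kappa$ is arbitrary, we also get $u_j=0$ for $j>\lambda$.
\end{proof}

\section{The action of $\SU$ and the proof of Theorem 1}

\begin{proof}[Proof of Theorem 2(ii) and (iii)]
On $U$ the function $\varphi$ is a smooth solution of an elliptic Monge--Amp\`ere equation with real analytic data. So $\varphi$ and the fields in $\kk$ are real analytic. Let $\mathcal A$ be the algebra of $\kk$-finite real analytic functions on $U$. The action of $\kk$ on $\mathcal A$ integrates to an action of $\SU$ by algebra automorphisms. The function $\varphi$ is invariant, and we have just shown that $R\subset\mathcal A$.

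Since $F$ is a derivation, the formula
\[
f(\pi_p(s,t))=\sum_{j=0}^k s^{k-j}t^j\,u_j(p),\qquad f\in R[k],
\]
defines a graded homomorphism $R\to\C[s,t]$. This is an equivariant morphism $\pi_p\colon\C^2\to X$ with $\pi_p(1,0)=p$. For $q\in\SU$ with first column $(s,t)$, put $p\cdot q=\pi_p(s,t)\in X$. By (5), $f(p\cdot q)=(qf)(p)$ for all $f\in R$. We claim that
\begin{equation}
a(p\cdot q)=(qa)(p)\qquad\text{for all }a\in\mathcal A,\text{ whenever }p\cdot q\in U .
\end{equation}
Fix $p$. For $q$ near $1$, the point $p\cdot q$ is given by the local flows of $\kk$, and (7) holds. The set $\pi_p^{-1}(\Sigma)$ lies in finitely many lines through $0$. So the $q$ with $p\cdot q\in U$ form the complement of finitely many circles in $S^3$. This complement is connected, and (7) follows by analytic continuation.

Now fix $q$ and consider $\Psi\colon U\to X$, $p\mapsto p\cdot q$. We must show that $\Psi(U)\subset U$. By (4), $\kk$ acts on the span of $I,J,K$ by infinitesimal rotations. So $I_q=qI$ is a parallel orthogonal complex structure. The map $(a,B)\mapsto da\circ B$ is $\kk$-equivariant on $\kk$-finite vectors. Applying $q$ to the equation $df\circ I=i\,df$ therefore shows that $\Psi$ is holomorphic on $(U,I_q)$.

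If $f\ne0$ vanishes on $\Sigma$, then $qf\ne0$ vanishes on $\Psi^{-1}(\Sigma)$. Hence $W=\Psi^{-1}(U)$ is the complement of a proper analytic subset of $(U,I_q)$. Taking $a=q^{-1}f$ in (7), for all $f\in R$, shows that $\Psi$ is injective on $W$. Taking $a=\varphi$ shows that $\varphi\circ\Psi=\varphi$ on $W$. Both sides are psh on $(U,I_q)$, so they agree on all of $U$.

Thus the strictly psh function $\varphi$ is constant on the fibers of $\Psi$, and the fibers are discrete. Near any $p\in U$ the map $\Psi$ is therefore finite and generically injective onto a neighborhood of $\Psi(p)$. Since $X$ is normal, it is a local isomorphism, and $\Psi(p)$ is a smooth point. It is not $o$, because $\varphi(\Psi(p))>0$. So $\Psi(U)\subset U$.

Now (7) holds for all $p$ and $q$. It shows that $p\cdot q$ is a right action of $\SU$ on $U$, generated by $\kk$. This proves (ii), and also $\pi_p(\C^2\setminus0)\subset U$. The form $\pi_p^*\sigma$ is regular on $\C^2\setminus0$ and has weight 2, so it equals $c\,ds\wedge dt$ with $c$ constant. At $(1,0)$ we find $c=\sigma(E,F)(p)=r(p)^2$.
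\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $w\in\SU$ have first column $(0,1)$, so that $w^2=-1$. For $f\in R[k]$ we have $wf=u_k$. This function is antiholomorphic by (6), since $u_{k+1}=0$. Put $f^\dagger=\overline{wf}$. It is holomorphic of weight $k$, so by normality it lies in $R[k]$. The map $\dagger$ is antilinear and multiplicative, and $f^{\dagger\dagger}=w^2f=(-1)^kf$.

The map $p\mapsto p\cdot w$ is antiholomorphic and preserves the span of the three K\"ahler forms. So it pulls $\sigma$ back to a constant multiple of $\bar\sigma$. We have
\begin{equation}
\pi_p(s,t)\cdot w=\pi_p(-\bar t,\bar s),
\end{equation}
and Theorem 2(iii) shows that the constant is 1. Hence $\dagger$ preserves the Poisson bracket.

Let $x=x^\dagger\in R[2]$, form the functions $u_j$ for $x$, and define $\xi$ by $\iota_\xi\sigma=dx$. Then
\[
\xi\varphi=h(\xi,E)=\sigma(\xi,F)=u_1 .
\]
Since $\bar x=u_2$, equation (5) gives $\bar u_1=\bar Fu_2=-u_1$. Thus $(\xi+\bar\xi)\varphi=0$. The real flow of $\xi$ consists of graded automorphisms of $X$, and it preserves $r$ and the volume. So it is unitary on each $R[k]$ for $\langle\ ,\ \rangle$.

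Finally let $f\in R[1]$, and write $df=\sum(a_i\,dp_i+b_i\,dq_i)$ in a coframe as in \S1. By (6), $df^\dagger=\sum(\bar b_i\,dp_i-\bar a_i\,dq_i)$. So $\{f,f^\dagger\}$ equals $|\partial f|^2$ up to sign.
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Theorem A and Theorem 2(i), the ring $R$ of a hyperk\"ahler cone is a graded model of $\Oh$.

(i) The fixed points of $\dagger$ form a real form of $R[2]$. It acts faithfully on a finite sum of the $R[k]$, and by skew-Hermitian operators on each of them. So $R[2]$ is reductive and each $R[k]$ is completely reducible. The bilinear form
\[
(f,f')\longmapsto\langle f,f'^\dagger\rangle=\int\kappa\,f\cdot wf'
\]
on $R[k]$ is nondegenerate. It is invariant under the real form, hence under $R[2]$. It is $(-1)^k$-symmetric, because $w$ preserves the measure and $w^2=-1$. The bracket on $R[1]$ is nondegenerate by Theorem 3.

(iii) Write $x=\sum x_k$ for $x\in\g$. The hypothesis and the nondegeneracy on $R[1]$ give $x_1=0$. Then $\g=\{\g,\g\}$ gives $x_0=0$. So $x\mapsto x_2$ is a homomorphism. Let $k\ge3$, and suppose $x_j=0$ for all $x\in\g$ and $2<j<k$. Then $x\mapsto x_k$ is a 1-cocycle with values in $R[k]$. By Whitehead's lemma $x_k=\{x_2,c\}$ for some $c\in R[k]$, and $\exp\ad c$ removes this component. The product of these automorphisms over all $k$ converges in $N$.

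For (ii) and (iv) we first show that \emph{every Poisson derivation of $\Oh$ preserving $\mathfrak m$ is $\ad z$ for some $z\in\prod_{k\ge2}R[k]$.} Its homogeneous component of degree $k-2$ is a Poisson derivation of $R$. This corresponds to a closed 1-form $\alpha$ on $U$ of weight $k$, and $k\alpha=d(\alpha(E))$. If $k\ne0$, the component therefore lies in $\ad R[k]$. If $k=0$, then $\pi_p^*\alpha$ is a regular 1-form of weight 0 on $\C^2\setminus0$, so it vanishes. Hence $\alpha(F)=0$ on $U$. Differentiating along vectors of type $(0,1)$ gives $\alpha\circ JQ=0$, so $\alpha=0$. The component with $k=1$ vanishes because $\mathfrak m$ is preserved.

Now let $R'$ be the model in (ii), or the ring $\C[Y]$ in (iv). Let $E'$ be its Euler derivation, scaled so that the bracket has degree $-2$. Then $E'=E+\ad z$ with $z=z_2+z_3+\cdots$. The operator $E'$ is diagonalizable on each quotient $\Oh/\prod_{k>j}R[k]$. So $D=E+\ad z_2$ is diagonalizable on each $R[k]$.

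Conjugation by $\exp\ad c$, with $c\in R[k]$ and $k\ge3$, changes $z_k$ by $-(D-2)c$ and leaves the lower terms alone. After conjugating by $N$ we may thus assume $(D-2)z_k=0$ for all $k\ge3$. Then $\ad(z-z_2)$ commutes with $D$ and is nilpotent on each quotient. Uniqueness of the Jordan decomposition gives $z=z_2$. Now $E$ and $E'$ commute. Each preserves the finite-dimensional eigenspaces of the other, so $R'=R$.

(iv) First use (iii) to conjugate $\g$ into $R[2]$. Then $z$ centralizes $\g$, and each $c$ above can be chosen in $R[k]^\g$. So $\g$ remains in $R[2]$.

(ii) The element $z=z_2$ lies in both $R[2]$ and $R'[2]$. Let $m(k,i)$ be the multiplicity of the eigenvalue $i$ of $\ad z$ on $R[k]$. Self-duality of $R[k]$ gives $m(k,i)=m(k,-i)$. Self-duality of $R'[k+i]$ gives $m(k,i)=m(k+2i,-i)$. So $m(k,i)$ is periodic in $k$ with period $2i$. It vanishes for $k<0$, and therefore vanishes whenever $i\ne0$. Thus $E'=E$.
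\end{proof}

\section{An application to the algebraicity of the metric}

The metric of Theorem A is obtained by solving a Monge--Amp\`ere equation. Nevertheless it is algebraic.

\begin{theorem}
On any hyperk\"ahler cone, the potential $r^2$ and the action of $\SU$ are semialgebraic on $U$. Both extend continuously to $X$.
\end{theorem}

\begin{proof}
We treat the $\pi_p$ as twistor lines, in the manner of [8]. Let $P$ be the affine scheme of graded homomorphisms $R\to\C[s,t]$. The conjugation $\dagger$ and the map $(s,t)\mapsto(-\bar t,\bar s)$ give $P$ a real structure. By (8), each $\pi_p$ is a real point.

The curvature annihilates $Z,IZ,JZ,KZ$, since their covariant derivatives are parallel. By the symmetry of the curvature tensor, $\pi_p^*T^{1,0}U$ is flat. So it has a parallel holomorphic frame over $\C^2\setminus0$. A Zariski tangent vector to $P$ at $\pi_p$ is a $\C^*$-invariant holomorphic section of this bundle. Since $\nabla E$ is the identity on $T^{1,0}U$, its coefficients in the frame are homogeneous of degree 1, hence linear.

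The tangent space thus has dimension at most $2n$. Near $\pi_p$, the real points of $P$ therefore lie in a real manifold of dimension $2n$. The map $p\mapsto\pi_p$ is a smooth section of evaluation at $(1,0)$, and $U$ has real dimension $2n$. Its image is therefore open and closed in the set of real points $\pi$ with $\pi(1,0)\in U$. A connected component of a semialgebraic set is semialgebraic. Hence so are the functions $u_j$, the action, the field $F$, and $\varphi=\sigma(E,F)$. We refer to [3] for the facts on semialgebraic sets used here and below.

Let $x\in X$, and let $c$ be a limit value of $\varphi|_U$ at $x$. Curve selection gives a real analytic arc $\gamma$ with $\gamma(0)=x$, with $\gamma(t)\in U$ for $t>0$, and with $\varphi(\gamma(t))\to c$ as $t\downarrow0$. The arc extends to a holomorphic disc in $X$, on which $\varphi$ is subharmonic. A segment is not thin at its endpoint, so $c=\varphi(x)$. Thus $\varphi$ is continuous on $X$. By the \L ojasiewicz inequality it is locally H\"older continuous.

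Next, $|\partial f|$ is bounded on annuli for every $f\in R$. To see this, cover an annulus, up to a nowhere dense set, by finitely many bounded semialgebraic charts. In each chart the volume has a positive semialgebraic density $\mu$. Suppose $|\partial f|$ is unbounded in one of them. Let $\epsilon(T)$ be the supremum of the $\epsilon$ such that $\{|\partial f|>T,\ \mu>\epsilon\}$ contains a ball of radius $\epsilon$. This is a positive semialgebraic function of $T$, so it decays at most polynomially. That contradicts Lemma 2.

Since $\SU$ acts by isometries, each function $u=qf$ also has bounded gradient on annuli. We extend $u$ to $X$ by an argument like that of Yang Li [12]. Let $\widetilde X\to X$ be a resolution that is an isomorphism over $U$, and work in a chart away from the fiber over $o$. Off the exceptional set, the Euclidean gradient and Laplacian satisfy $|\nabla_0u|^2\le C\Delta_0\varphi$. The bounded function $u$ thus lies in $W^{1,2}_{\rm loc}$. If $\beta$ is a H\"older exponent of $\varphi$, then on balls of radius $\epsilon$
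\[
\int_{B_\epsilon}|\nabla_0u|^2\le C\epsilon^{2n-2+\beta},
\]
the integral being Euclidean. By Morrey's lemma $u$ extends continuously across the exceptional set.

A small holomorphic disc in a fiber of the resolution is a limit of translates not contained in the exceptional set. On these translates $\varphi$ tends uniformly to a constant, so the mass of $dd^c\varphi$ on smaller discs tends to $0$. A constant times this mass bounds the Dirichlet integral of $u$. Hence $u$ is constant on the original disc. The fibers are connected, so $u$ descends to a continuous function on $X\setminus\{o\}$. It is continuous at $o$ by homogeneity. The $u_j$ are linear combinations of such functions. Therefore $p\mapsto\pi_p$, and with it the action, extends continuously to $X$.
\end{proof}

\end{document}
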